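\documentclass[12pt,oneside]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\B{\mathcal{B}}
\def\H{\mathcal{H}}
\def\K{\mathcal{K}}
\def\U{\mathcal{U}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{Non-MF tensor products of MF algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the minimal tensor product of two MF algebras need not be MF.
In particular, there is a simple unital MF algebra with a unique trace whose
tensor square is not MF. The method also gives an MF algebra with an infinite
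tensor square, and shows that the tensor square of the Calkin algebra has
trivial $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

MF algebras were introduced by Blackadar and Kirchberg \cite{BK}. They connect
C*-algebra theory with the norms of large matrices: a finitely generated
C*-algebra is MF exactly when the norms of polynomials in its generators are
the limits of the norms of the same polynomials in matrices. The following
theorem describes their known behaviour under the minimal tensor product,
which we denote by $\otimes$ throughout.

\begin{thm}[see Blackadar--Kirchberg \cite{BK} and Hadwin--Shen \cite{HS}]
\label{thm:known}
Let $A$ and $B$ be MF algebras. Then $A\otimes B$ is MF in each of the
following cases:
\begin{itemize}
\item one of the two algebras is exact,
\item one of the two algebras is quasidiagonal.
\end{itemize}
\end{thm}

For arbitrary MF algebras, tensoring matrix models gives an MF completion of
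the algebraic tensor product, but its norm may exceed the minimal one. This
leaves the question whether $A\otimes B$ is always MF. It goes back to
\cite{BK} and, to our knowledge, has remained open. A counterexample has to
exclude all matrix models of $A\otimes B$, including those which are not
tensor products of models of the factors.

The corresponding question for the weaker property of stable finiteness was
recently answered in \cite{OAI}: two simple unital stably finite C*-algebras
can have a properly infinite tensor product, even when one of them is
$C^*_r(F_2)$. This does not decide the question for MF algebras. Since
$C^*_r(F_2)$ is exact and MF \cite{HT}, Theorem \ref{thm:known} shows that the
other factor in that example is not MF.

We show that the answer is negative, even in the presence of faithful traces:

\begin{thm}\label{thm:main}
There are finitely generated unital MF algebras $A$ and $B$, each with a
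faithful tracial state, such that $A\otimes B$ is not MF.
\end{thm}

Combining the construction with a theorem of Collins and Male \cite{CM}, we get:

\begin{cor}\label{cor:simple}
There is a separable simple unital MF algebra $D$ with a unique tracial state
such that $D\otimes D$ is not MF.
\end{cor}

These tensor products have faithful traces, so they are stably finite. Without
faithful traces even finiteness can be lost, and for the same reason
$K$-theory can collapse:

\begin{thm}\label{thm:corona}
\begin{itemize}
\item[(i)] There is a finitely generated unital MF algebra $E$ such that
$E\otimes E$ contains a non-unitary isometry.
\item[(ii)] The Calkin algebra $Q$ satisfies $K_0(Q\otimes Q)=K_1(Q\otimes Q)=0$.
\end{itemize}
\end{thm}

Our main tool is the projection with which \v Spakula \cite{Sp} proved that
the uniform Roe algebras of certain expanders are not $K$-exact, following
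Wassermann \cite{Wa}, Higson--Lafforgue--Skandalis \cite{HLS} and Ozawa
\cite{Oz}. It projects onto the invariant vectors in a tensor product of two
sums of finite-dimensional representations. A spectral gap puts it in the
minimal tensor product. It detects pairs of equal summands, and it vanishes at
infinity. We arrange the summands in a tower, and use this projection to cut
out a corner in which the tower never ends. A dimension argument shows that
such a corner has no matrix models.

Two other ingredients have precedents. The compactness argument in Claim
\ref{cl:choice} is of the kind used by Junge and Pisier \cite{JP}. The idea of
obstructing the MF property by a Kazhdan projection together with a proper
self-embedding of a property (T) group occurs in the recent constructions of
non-MF groups, see \cite{Eck}. Claim \ref{cl:notMF} is a version of that idea
suited to our corner.

\smallskip

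Section \ref{sec:def} collects the definitions and the representations we use.
Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, Corollary
\ref{cor:simple} in Section \ref{sec:simple}, and Theorem \ref{thm:corona} in
Section \ref{sec:corona}.

\section{Definitions}\label{sec:def}

\subsection{MF algebras}

\begin{defn}
A separable C*-algebra is \emph{MF} if it embeds into
$\prod_nM_{d_n}/\bigoplus_nM_{d_n}$ for some sequence $(d_n)$.
\end{defn}

The property passes to subalgebras. For a unital algebra the embedding can be
taken unital, by lifting the unit to a sequence of projections.

\begin{defn}
Let $x$ be a finite tuple generating a unital C*-algebra $A$, and let $\tau$
be a tracial state on $A$. Tuples of matrices $X_k$ \emph{converge strongly}
to $x$ in $(A,\tau)$ if
$$
\|P(X_k)\|\to\|P(x)\|\quad\text{and}\quad \tr P(X_k)\to\tau(P(x))
$$
for every noncommutative *-polynomial $P$. Here $\tr$ is the normalized trace.
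\end{defn}

The first of these two conditions implies that $A$ is MF.

\subsection{Property (T)}

Let $\Gamma=\Z^3\rtimes\SL_3(\Z)$. It is a lattice in $\R^3\rtimes\SL_3(\R)$,
and so has property (T) \cite[Chapter 1]{BHV}. Fix a finite symmetric
generating set $\Sigma$ containing the identity, and put
$\mu=|\Sigma|^{-1}\sum_{g\in\Sigma}g\in\C\Gamma$. There is $0<\kappa<1$ such
that:
\begin{itemize}
\item[(F1)] Every unitary representation $\theta$ without nonzero invariant
vectors satisfies $\|\theta(\mu)\|\le\kappa$.
\end{itemize}
Hence the powers of $\mu$ converge in the full group C*-algebra to the
\emph{Kazhdan projection} $p$, which acts in every representation as the
projection onto the invariant vectors. If $\theta,\theta'$ take values in the
unitary groups of C*-algebras $A,B$, then
$(\theta\otimes\theta')(p)\in A\otimes B$.

Invariant vectors in a tensor product are Hilbert--Schmidt intertwiners. This
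gives two standard facts:
\begin{itemize}
\item[(F2)] If $\theta\otimes\theta'$ has a nonzero invariant vector, then
both $\theta$ and $\theta'$ have a nonzero finite-dimensional
subrepresentation.
\item[(F3)] A finite-dimensional irreducible representation $\nu$ is contained
in $\theta$ if and only if $(\theta\otimes\bar\nu)(p)\ne0$. Thus, if $\nu$ is
not contained in $\theta$, it is not contained in the composition of $\theta$
with any representation of the C*-algebra generated by $\theta(\Gamma)$.
\end{itemize}
We also use Haagerup's inequality (see \cite[Chapter 7]{Pi}) for finite
families of operators:
\begin{equation}\label{eq:CS}
\Bigl\|\sum a_g\otimes b_g\Bigr\|\le
\Bigl\|\sum a_g\otimes\bar a_g\Bigr\|^{1/2}
\Bigl\|\sum b_g\otimes\bar b_g\Bigr\|^{1/2}.
\end{equation}

\subsection{The representations}

For $N\ge2$, let $X_N$ be the set of points of order exactly $N$ in
$\R^3/\Z^3$, and let $H_N=\ell^2X_N$. Its dimension is
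$h_N=N^3\prod_{q\mid N}(1-q^{-3})$, with the product over primes, so
$N^3/2<h_N\le N^3$. Define
$$
(\pi_N(a,\gamma)\xi)(x)=e^{2\pi i\langle a,x\rangle}\,\xi(\gamma^{T}x),
\qquad (a,\gamma)\in\Gamma,\ \xi\in H_N.
$$
The group $\Z^3$ acts by distinct characters on the point masses, and
$\SL_3(\Z)$ is transitive on $X_N$. So the $\pi_N$ are irreducible and
pairwise inequivalent.

The antiunitary involution $\xi\mapsto\overline{\xi(-\,\cdot\,)}$ commutes
with $\pi_N$. Choose an orthonormal basis
$\epsilon^N_1,\dots,\epsilon^N_{h_N}$ fixed by it. In this basis $\pi_N$ has
real matrices. By Schur's lemma, $\pi_N\otimes\pi_M$ has no nonzero invariant
vectors for $N\ne M$, and the invariant vectors of $\pi_N\otimes\pi_N$ are the
multiples of
$$
\Omega_N=h_N^{-1/2}\sum_l\epsilon^N_l\otimes\epsilon^N_l .
$$
Let $w_{N,M}:H_N\to H_M$ send $\epsilon_l^N$ to $\epsilon_l^M$ for
$l\le\min(h_N,h_M)$, and the remaining basis vectors to $0$. Then
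\begin{equation}\label{eq:overlap}
\langle(w_{N,M}\otimes w_{N,M})\Omega_N,\Omega_M\rangle
=\Bigl(\frac{\min(h_N,h_M)}{\max(h_N,h_M)}\Bigr)^{1/2}.
\end{equation}

The powers of $2$ play a special role. For $j\ge1$ write $L_j=H_{2^j}$ and
$\rho_j=\pi_{2^j}$. The preimage of $X_{2^j}$ under $x\mapsto2x$ is
$X_{2^{j+1}}$. Hence $\dim L_{j+1}=8\dim L_j$, and
$(s_j\xi)(x)=8^{-1/2}\xi(2x)$ defines an isometry $s_j:L_j\to L_{j+1}$. Let
$\alpha:\Gamma\to\Gamma$ be the embedding $\alpha(a,\gamma)=(2a,\gamma)$. The
elements of $\{0,1\}^3\subset\Z^3$ represent the left cosets of
$\alpha(\Gamma)$. We have
\begin{equation}\label{eq:ind}
\rho_{j+1}(\alpha(g))s_j=s_j\rho_j(g)\quad(g\in\Gamma),\qquad
s_j^*\rho_{j+1}(a)s_j=0\quad(a\in\Z^3\setminus2\Z^3).
\end{equation}
The first identity is immediate from the formulas. The second holds because
$e^{2\pi i\langle a,x\rangle}$ sums to zero over each fibre of $x\mapsto2x$.

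\begin{lem}\label{lem:infty}
Let $\rho_\infty$ be the representation of $\Gamma$ in
$\prod_j\B(L_j)/\bigoplus_j\B(L_j)$ given by $(\rho_j)_j$. In any unital
representation of this algebra, $\rho_\infty$ has no nonzero
finite-dimensional subrepresentation.
\end{lem}

\begin{proof}
For a finite-dimensional irreducible $\nu$, the element
$(\rho_\infty\otimes\bar\nu)(p)$ is represented by the sequence
$((\rho_j\otimes\bar\nu)(p))_j$, which has at most one nonzero term. Apply
(F3).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Put $c=128$, and fix isometries $S_1,\dots,S_c$ on a Hilbert space $\K$ with
$\sum_iS_iS_i^*=1$. Let $I\subset\{1,2,\dots\}$ be a finite or infinite
interval. For $j\in I$ choose a \emph{label} $N_j$ with $2^j\le N_j<2^{j+1}$,
and put $V_j=H_{N_j}\otimes L_j$. We call $V_j\otimes\K$ the \emph{$j$-th
level}. The \emph{tower} with these labels is the tuple of contractions
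$$
\bigl(\sigma(g),\ \rho(g),\ t_i\bigr)_{g\in\Sigma,\ 1\le i\le c}
\quad\text{on}\quad\bigoplus_{j\in I}V_j\otimes\K
$$
defined as follows. The representations $\sigma$ and $\rho$ act on the $j$-th
level by $\pi_{N_j}\otimes1\otimes1$ and $1\otimes\rho_j\otimes1$. The
operator $t_i$ maps the $j$-th level to the $(j+1)$-st by
$$
w_{N_j,N_{j+1}}\otimes s_j\otimes S_i^*,
$$
and vanishes on the last level if there is one. In every tower $\sigma$ and
$\rho$ commute, and \eqref{eq:ind} gives
\begin{equation}\label{eq:tower}
\rho(\alpha(g))t_i=t_i\rho(g)\qquad(g\in\Gamma).
\end{equation}

A finite tower is an infinite multiple of a tuple of matrices. To see this,
let $n$ be its last level, and identify the copy of $\K$ at level $j$ with
$(\C^c)^{\otimes(n-j)}\otimes\K$ by
\begin{equation}\label{eq:fd}
\delta_{i_1}\otimes\dots\otimes\delta_{i_{n-j}}\otimes\eta\ \longmapsto\
S_{i_1}\cdots S_{i_{n-j}}\eta .
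\end{equation}
Then $S_i^*$, as a map from level $j$ to level $j+1$, becomes contraction of
the first tensor factor with $\delta_i$. So the tower acts trivially on the
last factor $\K$. We call the resulting tuple on
$\bigoplus_{j\in I}V_j\otimes(\C^c)^{\otimes(n-j)}$ its \emph{matrix form}.

\begin{claim}\label{cl:choice}
There are intervals $I_k=[j_k,j_k+k]$ with $j_{k+1}>j_k+k$, and for each $k$
three distinct integers $m_k,m_k',m_k''\in[0,2^{j_k})$, with the following
property. Let $T_k,T_k',T_k''$ be the towers over $I_k$ with labels $2^j+m_k$,
$2^j+m_k'$, $2^j+m_k''$. Then for every *-polynomial $P$,
\begin{itemize}
\item[($\star$)] $\|P(T_k)\|-\|P(T_k')\|\to0$ and
$\|P(T_k)\|-\|P(T_k'')\|\to0$.
\end{itemize}
\end{claim}

\begin{proof}
Enumerate the *-polynomials with coefficients in $\mathbb Q(i)$ as
$P_1,P_2,\dots$. As $Y$ runs over all towers, the vector
$(\|P_l(Y)\|)_{l\le k}$ stays in a bounded subset of $\R^k$. Cover this subset
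by $b_k$ cubes of side $1/k$. Choose $j_k>j_{k-1}+k-1$ with $2^{j_k}>2b_k$,
where $j_0=0$. Among the $2^{j_k}$ towers over $I_k$ with labels $2^j+m$,
$0\le m<2^{j_k}$, three give vectors in the same cube. This proves ($\star$)
for each $P_l$. The general case follows by approximating coefficients.
\end{proof}

Let $T$ be the tower over all $j\ge1$ with labels $N_j=2^j+m_k$ for $j\in I_k$,
and $N_j=2^j$ for the remaining $j$. Let $T^{(k)}$ be the finite tower with the
same labels over $[1,n_k]$, where $n_k=j_k+k$. We define $A$ and $B$ to be the
C*-algebras generated by the tuples
$$
x=T\oplus\bigoplus_kT_k'\qquad\text{and}\qquad x'=T\oplus\bigoplus_kT_k''
$$
respectively. Both are unital, and we keep the letters $\sigma,\rho,t_i$ for
their generators. Finally, we put
$$
e=(\sigma\otimes\sigma)(p)\in A\otimes B,\qquad C=e(A\otimes B)e.
$$
We record three features of the construction:
\begin{itemize}
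\item $T$ has no last level, while its finite approximations $T^{(k)}$ do.
\item By ($\star$), the upper end of $T^{(k)}$ is imitated in norm by $T_k'$
inside $A$, and by $T_k''$ inside $B$.
\item A label determines its level. Hence the only labels which occur in both
$x$ and $x'$ are those of $T$, and each of them occurs exactly once in each.
\end{itemize}
Four claims complete the proof. We first state them and explain their roles,
and then prove them in turn.

\begin{claim}\label{cl:norm}
For every *-polynomial $P$,
$$
\lim_k\ \max\bigl\{\|P(T^{(k)})\|,\|P(T_1')\|,\dots,\|P(T_k')\|\bigr\}=\|P(x)\|.
$$
The same holds for $x'$ with $T_l''$ in place of $T_l'$.
\end{claim}

Since finite towers are multiples of matrices, this shows that $A$ and $B$ are
MF. It is the only place where ($\star$) is used.

\begin{claim}\label{cl:trace}
There are a faithful tracial state $\tau$ on $A$ and tuples of matrices
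converging strongly to $x$ in $(A,\tau)$. The same holds for $x'$ and $B$.
\end{claim}

This is the purpose of the isometries $S_i$. In the matrix form of $T^{(k)}$
they make the dimensions of the levels decrease geometrically, so that every
fixed level keeps a positive share of the trace.

\begin{claim}\label{cl:corner}
There are a unitary representation $u$ of $\Gamma$ in $C$ and elements
$y_1,\dots,y_r\in C$ such that
\begin{itemize}
\item[(a)] $u(\alpha(g))y_i=y_iu(g)$ for all $g\in\Gamma$ and all $i$,
\item[(b)] $\sum_iy_i^*y_i$ is invertible in $C$,
\item[(c)] $\|(u\otimes\rho_1)(\mu)\|=1$.
\end{itemize}
\end{claim}

Condition (b) expresses that the tower never ends. Its analogue in $A$ fails
because of the last levels of the $T_k'$. The projection $e$ removes those
levels, as their labels do not occur in $B$.

\begin{claim}\label{cl:notMF}
A unital C*-algebra $C$ with $u$ and $y_1,\dots,y_r$ satisfying (a)--(c) is not
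MF.
\end{claim}

Informally, (c) says that $u$ contains $\rho_1$, while (a) and (b) say that if
$u$ contains $\rho_j$, then it contains $\rho_{j+1}$. This is impossible in
finite dimensions, and property (T) makes the argument stable under small
errors. As $C$ is a subalgebra of $A\otimes B$, Theorem \ref{thm:main} follows
from the four claims.

\begin{proof}[Proof of Claim \ref{cl:norm}]
If $\xi$ is supported on finitely many levels, then $P(T^{(k)})\xi=P(T)\xi$ for
large $k$. So $\liminf_k\|P(T^{(k)})\|\ge\|P(T)\|$, which gives the lower
bound. It remains to show that $\limsup_k\|P(T^{(k)})\|\le\|P(x)\|$.

Let $P$ have degree at most $d$, and put $R=P(T^{(k)})$. For $W\subset\Z$ let
$\chi_W$ be the projection onto the levels with index in $W$. Fix $\ell\ge1$.
Let $W_0$ run over all intervals of $\ell$ consecutive integers, and let $W$
denote the $d$-neighbourhood of $W_0$. Since $R$ moves levels by at most $d$,
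we have $\chi_{W_0}R=\chi_{W_0}R\chi_W$. Therefore
$$
\ell\|R\xi\|^2=\sum_{W_0}\|\chi_{W_0}R\chi_W\xi\|^2
\le(\ell+2d)\,\sup_W\|R\chi_W\|^2\,\|\xi\|^2 .
$$

The operator $R\chi_W$ involves only the levels in the $d$-neighbourhood $W^+$
of $W$, which consists of $\ell+4d$ integers. Suppose $k\ge\ell+4d$. If
$\max W^+\le n_k$, then $R\chi_W=P(T)\chi_W$. Otherwise $\min W^+\ge j_k$, and
then $R\chi_W=P(T_k)\chi_W$. Hence
$$
\|P(T^{(k)})\|\le(1+2d/\ell)^{1/2}\max\{\|P(T)\|,\|P(T_k)\|\}.
$$
Both $\|P(T)\|$ and $\|P(T_k')\|$ are at most $\|P(x)\|$. We conclude by
($\star$), letting first $k\to\infty$ and then $\ell\to\infty$. The proof for
$x'$ is the same.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:trace}]
Let $\U\subset\B(\K)$ be the UHF algebra generated by the operators
$S_{i_1}\cdots S_{i_l}S_{i'_l}^*\cdots S_{i'_1}^*$, and let $\tau_0$ be its
unique tracial state, which is faithful. Write $\chi_j$ for the projection onto
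the $j$-th level. Under \eqref{eq:fd}, the matrix algebra
$\B((\C^c)^{\otimes(n-j)})$ becomes a unital subalgebra of $\U$. So
$\chi_jP(T^{(k)})\chi_j\in\B(V_j)\otimes\U$, and the normalized trace of $P$ in
the matrix form of $T^{(k)}$ equals
\begin{equation}\label{eq:trace}
\frac1{Z_k}\sum_{j\le n_k}c^{-j}(\Tr\otimes\tau_0)(\chi_jP(T^{(k)})\chi_j),
\qquad Z_k=\sum_{j\le n_k}c^{-j}\dim V_j .
\end{equation}
We have $\dim V_j\le8\cdot64^j$, so $Z=\sum_jc^{-j}\dim V_j$ is finite. For
fixed $j$ and large $k$, $\chi_jP(T^{(k)})\chi_j=\chi_jP(T)\chi_j$. It follows
that $\chi_jz\chi_j\in\B(V_j)\otimes\U$ for every $z$ in the C*-algebra
$C^*(T)$, and that
$$
\tau_\infty(z)=\frac1Z\sum_jc^{-j}(\Tr\otimes\tau_0)(\chi_jz\chi_j)
$$
defines a state on $C^*(T)$. It is faithful, because a nonzero positive $z$ has
$\chi_jz\chi_j\neq0$ for some $j$. By dominated convergence, \eqref{eq:trace}
tends to $\tau_\infty(P(T))$. In particular $\tau_\infty$ is tracial.

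Let $\tr_l$ be the normalized trace of the matrix form of $T_l'$. We regard
$\tau_\infty$ and $\tr_l$ as traces on $A$, and put
$$
\tau=\tfrac12\tau_\infty+\sum_{l\ge1}2^{-l-1}\tr_l .
$$
This is a faithful tracial state, since $x=T\oplus\bigoplus_lT_l'$. Let $X_k$
be a direct sum of copies of the matrix forms of $T^{(k)},T_1',\dots,T_k'$.
Choose the multiplicities so that these towers take up the fractions
$\frac12+2^{-k-1},2^{-2},\dots,2^{-k-1}$ of the total dimension. Then
$\tr P(X_k)\to\tau(P(x))$, and $\|P(X_k)\|\to\|P(x)\|$ by Claim \ref{cl:norm}.
The proof for $B$ is the same.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:corner}]
The algebra $A\otimes B$ acts faithfully on the tensor product of the spaces of
$x$ and $x'$. This space is the direct sum of the tensor products of a level of
$x$ with a level of $x'$. Such a summand contains nonzero
$\sigma\otimes\sigma$-invariant vectors only if the two labels agree, that is,
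only if both are the same level of $T$. After reordering tensor factors, the
range of $e$ is therefore
\begin{equation}\label{eq:range}
\bigoplus_{j\ge1}\ \C\Omega_{N_j}\otimes(L_j\otimes\K)\otimes(L_j\otimes\K).
\end{equation}

The operators $\rho(g)\otimes1$ commute with $e$. Put
$$
u(g)=e(\rho(g)\otimes1),\qquad y_{ii'}=e(t_i\otimes t_{i'})e\qquad(1\le i,i'\le c).
$$
Condition (a) follows from \eqref{eq:tower}. On the first summand of
\eqref{eq:range}, $u$ is a multiple of $\rho_1$. Since $\rho_1\otimes\rho_1$
has a nonzero invariant vector, (c) holds.

The operator $y_{ii'}$ maps the $j$-th summand of \eqref{eq:range} to the
$(j+1)$-st by
$$
\Omega_{N_j}\otimes\eta\ \longmapsto\ \beta_j\,\Omega_{N_{j+1}}\otimes
(s_j\otimes S_i^*\otimes s_j\otimes S_{i'}^*)\eta ,
$$
where $\beta_j$ is the number \eqref{eq:overlap} for $N=N_j$, $M=N_{j+1}$. Both
$h_{N_j}$ and $h_{N_{j+1}}$ lie between $8^j/2$ and $8^{j+2}$, so
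$\beta_j^2\ge1/128$. Since $s_j$ is an isometry and $\sum_iS_iS_i^*=1$, the
operator $\sum_{i,i'}y_{ii'}^*y_{ii'}$ acts on the $j$-th summand as the scalar
$\beta_j^2$. This proves (b).
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:notMF}]
Suppose that $C$ is a unital subalgebra of $\prod_nM_{d_n}/\bigoplus_nM_{d_n}$.
For $g\in\Sigma$, lift $u(g)$ to a sequence of contractions $(u_n(g))_n$, and
put
$$
\lambda(n,j)=\Bigl\|\frac1{|\Sigma|}\sum_{g\in\Sigma}u_n(g)\otimes\rho_j(g)\Bigr\|.
$$
Fix $\lambda_0$ with $\sqrt\kappa<\lambda_0<1$.

We first show that, for fixed $n$, only finitely many $j$ satisfy
$\lambda(n,j)\ge\lambda_0$. Represent $\prod_j\B(L_j)/\bigoplus_j\B(L_j)$
faithfully on a Hilbert space. By Lemma \ref{lem:infty} and (F2),
$\rho_\infty\otimes\bar\rho_\infty$ has no nonzero invariant vectors. So
\eqref{eq:CS} and (F1) give
$$
\limsup_j\lambda(n,j)
=\Bigl\|\frac1{|\Sigma|}\sum_{g\in\Sigma}u_n(g)\otimes\rho_\infty(g)\Bigr\|
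\le\|(\rho_\infty\otimes\bar\rho_\infty)(\mu)\|^{1/2}\le\sqrt\kappa<\lambda_0 .
$$

By (c), $\limsup_n\lambda(n,1)=1$. Pass to a subsequence on which
$\lambda(n,1)\ge\lambda_0$. We still have a unital *-homomorphism from $C$ to
$\prod_nM_{d_n}/\bigoplus_nM_{d_n}$, and injectivity is not needed any more.
Let $j(n)$ be the largest $j$ with $\lambda(n,j)\ge\lambda_0$. Thus
\begin{equation}\label{eq:max}
\lambda(n,j(n))\ge\lambda_0>\lambda(n,j(n)+1)\qquad\text{for all }n.
\end{equation}

Put $G_n=L_{j(n)}\oplus L_{j(n)+1}$, and represent
$$
\prod_nM_{d_n}\otimes\B(G_n)\Big/\bigoplus_nM_{d_n}\otimes\B(G_n)
$$
faithfully and unitally on a Hilbert space $\H$. The decomposition of $G_n$
gives a decomposition $\H=\H_0\oplus\H_1$. The algebra $C$ acts on $\H$ through
the first tensor factors. Through the second tensor factors, the sequences
$(\rho_{j(n)})_n$ and $(\rho_{j(n)+1})_n$ define representations $\theta_0$ on
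$\H_0$ and $\theta_1$ on $\H_1$, and $(s_{j(n)})_n$ defines an isometry
$s:\H_0\to\H_1$. All three commute with $C$, and they satisfy the relations
\eqref{eq:ind}. Consider the unitary representations
$$
U_0(g)=u(g)\theta_0(g)\ \text{ on }\H_0,\qquad
U_1(g)=u(g)\theta_1(g)\ \text{ on }\H_1 .
$$
By \eqref{eq:max}, $\|U_0(\mu)\|\ge\lambda_0>\kappa$ and
$\|U_1(\mu)\|\le\lambda_0<1$.

By (F1), $U_0$ has an invariant vector $\xi\neq0$. By (b), $y_i\xi\ne0$ for
some $i$. Then $\eta=sy_i\xi$ is a nonzero vector in $\H_1$. By (a) and
\eqref{eq:ind},
$$
U_1(\alpha(g))\eta=sy_iU_0(g)\xi=\eta\qquad(g\in\Gamma).
$$
Summing over the cosets of $\alpha(\Gamma)$, we obtain a $U_1$-invariant vector
$$
\zeta=\sum_{a\in\{0,1\}^3}U_1(a)\eta .
$$
Its eight terms are pairwise orthogonal. Indeed, for distinct
$a,b\in\{0,1\}^3$, the second relation in \eqref{eq:ind} gives
$$
\langle U_1(a)\eta,U_1(b)\eta\rangle
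=\langle u(a-b)\,s^*\theta_1(a-b)s\,y_i\xi,\ y_i\xi\rangle=0 .
$$
So $\zeta\ne0$ and $\|U_1(\mu)\|=1$, a contradiction.
\end{proof}

\section{Simple algebras coming from free products}\label{sec:simple}

To deduce Corollary \ref{cor:simple} we use two published results. In both,
$C(\T)$ carries the Haar trace and $*$ is the reduced free product.
\begin{itemize}
\item (Collins--Male \cite{CM}.) Suppose that tuples $Y_d$ of $d\times d$
matrices converge strongly to $y$ in $(D_0,\tau)$ as $d\to\infty$, where $\tau$
is faithful. Let $U_d,U_d'$ be independent Haar distributed $d\times d$
unitaries. Then almost surely $(Y_d,U_d,U_d')$ converges strongly to the
canonical generators of $D_0*C(\T)*C(\T)$.
\item (Avitzour \cite{Av}.) Let $(D_1,\tau_1)$ and $(D_2,\tau_2)$ be unital
C*-algebras with faithful tracial states. Suppose there are unitaries
$a\in D_1$ and $b,b'\in D_2$ with
$\tau_1(a)=\tau_2(b)=\tau_2(b')=\tau_2(b^*b')=0$. Then $D_1*D_2$ is simple and
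has a unique tracial state.
\end{itemize}

Let $D_0=A\oplus B\oplus\C$. Give it the faithful tracial state which assigns
weight $\frac13$ to each summand, using the traces of Claim \ref{cl:trace}. It
is generated by $(x,0,0)$, $(0,x',0)$ and $(0,0,1)$.

These generators have strongly convergent models of every large size $d$. Let
$X_k$ and $X_k'$ be the models of $x$ and $x'$ from Claim \ref{cl:trace}, of
sizes $d_k$ and $d_k'$. Let $k=k(d)$ tend to infinity so slowly that
$(d_k+d_k')/d\to0$. Take $\lfloor d/(3d_k)\rfloor$ copies of $X_k$ and
$\lfloor d/(3d_k')\rfloor$ copies of $X_k'$, and use the remaining dimensions
for the summand $\C$.

Now put $D=D_0*C(\T)*C(\T)$. By the first result, $D$ is MF. Apply the second
with $D_1=D_0*C(\T)$ and $D_2=C(\T)$, taking for $a$ and $b$ the two canonical
unitaries, and $b'=b^2$. It shows that $D$ is simple with a unique tracial
state. Finally, $D\otimes D$ contains $A\otimes B$, so it is not MF. This
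proves Corollary \ref{cor:simple}.

Our argument does not decide whether the factors in Theorem \ref{thm:main} can
be reduced group C*-algebras.

\section{Coronas}\label{sec:corona}

For Theorem \ref{thm:corona}, the labels $2^j$ alone are enough. Let
$F=\bigoplus_{j\ge1}L_j$. In this section $\rho$ denotes $\bigoplus_j\rho_j$,
and $w$ is the isometry of $F$ with components $w_{2^j,2^{j+1}}$. In
$\B(F)\otimes\B(F)$ put
\begin{equation}\label{eq:ev}
e=(\rho\otimes\rho)(p),\qquad v=\sqrt8\;e(w\otimes w)e .
\end{equation}
Then $e$ is the projection onto the closed span of the vectors $\Omega_{2^j}$.
By \eqref{eq:overlap}, $v\Omega_{2^j}=\Omega_{2^{j+1}}$.

\begin{proof}[Proof of Theorem \ref{thm:corona}(i)]
Compress $\rho$ and $w$ to $F_n=\bigoplus_{j\le n}L_j$. Let $f$ and $q$ be the
projections of $F_n$ onto $L_1$ and $L_n$. As $n$ varies, we obtain
$\rho(g),w,f,q\in\prod_n\B(F_n)$, and we define $e,v$ from them by
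\eqref{eq:ev}. On $F_n\otimes F_{n'}$, the projection $e$ has range spanned by
the $\Omega_{2^j}$ with $j\le\min(n,n')$, and $v$ is the truncated shift on
these vectors. Hence
$$
v^*v=e\bigl((1-q)\otimes(1-q)\bigr),\qquad vv^*=e-e(f\otimes f).
$$

Let $E$ be the unital MF algebra generated by the images of
$\rho(\Sigma),w,f,q$ in $\prod_n\B(F_n)/\bigoplus_n\B(F_n)$. The two identities
pass to $E\otimes E$. In the corner cut out by $q$, the representation $\rho$
is $\rho_\infty$. So Lemma \ref{lem:infty} and (F2) give
$e(q\otimes1)=e(1\otimes q)=0$ in $E\otimes E$, and thus $v^*v=e$. In the
corner cut out by $f$, it is a nonzero multiple of $\rho_1$, so
$e(f\otimes f)\ne0$. Therefore $v+1-e$ is a non-unitary isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corona}(ii)]
Let $Q$ be the Calkin algebra of $H$, and $Q'$ that of $H\otimes F$. The maps
$a\mapsto a\otimes1$ and $b\mapsto1\otimes b$ induce commuting unital
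*-homomorphisms $\iota:\B(H)\to Q'$ and $\jmath:\B(F)\to Q'$. We write $e,v$
also for the images of \eqref{eq:ev} under $\jmath\otimes\jmath$. Let
$\chi_j\in Q'$ be the image of the projection onto $L_j$, and put
$e_j=e(\chi_j\otimes\chi_j)$. Then $v^*v=e$ and $vv^*=e-e_1$. Define a
*-homomorphism
$$
\Psi:\B(H)\otimes\B(H)\to Q'\otimes Q',\qquad\Psi(z)=(\iota\otimes\iota)(z)\,e .
$$

We show that $\Psi$ factors through $Q\otimes Q$. Represent $Q'$ faithfully and
unitally on $\H$, and let $\H_\infty$ be the orthogonal complement of
$\bigoplus_j\chi_j\H$. Any finite-dimensional irreducible representation is
absent from $\bigoplus_{j>J}\rho_j$ for large $J$. By (F3), it is then absent
from the restriction of $\jmath\circ\rho$ to $\H_\infty$. So by (F2), $e$
vanishes on $\H_\infty\otimes\H$ and on $\H\otimes\H_\infty$. Hence $e$ is the
strong sum of the $e_j$. Since $L_j$ is finite-dimensional, the map
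$a\mapsto\iota(a)\chi_j$ kills the compact operators, and so defines
$\phi_j:Q\to Q'$. Writing $\dot z$ for the image of $z$ in $Q\otimes Q$, we get
$$
\Psi(z)=\bigoplus_j\ e_j\,(\phi_j\otimes\phi_j)(\dot z).
$$
Thus $\Psi(z)$ depends only on $\dot z$, and we regard $\Psi$ as defined on
$Q\otimes Q$.

Let $\Psi_1=e_1\Psi$. The partial isometry $v$ commutes with the image of
$\iota\otimes\iota$. So $\Psi$ is the orthogonal sum of $\Psi_1$ and
$v\Psi(\cdot)v^*$. On $K$-theory this gives $\Psi_*=(\Psi_1)_*+\Psi_*$, that
is, $(\Psi_1)_*=0$.

On the other hand, $\chi_1Q'\chi_1=Q\otimes\B(L_1)$, and $e_1$ corresponds to
the rank one projection onto $\Omega_2\in L_1\otimes L_1$. So $\Psi_1$ is an
isomorphism of $Q\otimes Q$ onto the corner $e_1(Q'\otimes Q')e_1$. This corner
is full, because a minimal tensor product of simple C*-algebras is simple.
Hence $(\Psi_1)_*$ is an isomorphism, and $K_*(Q\otimes Q)=0$.
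\end{proof}

In particular, $Q$ is not $K$-exact in the sense of \cite{Sp}. Indeed,
$K_*(\B(H)\otimes Q)=0$ by the usual Eilenberg swindle. A six-term exact
sequence for the Calkin extension tensored with $Q$ would therefore give
$K_0(Q\otimes Q)\cong K_1(Q)=\Z$.

\begin{thebibliography}{99}
\bibitem{Av} D. Avitzour, \emph{Free products of C*-algebras}, Trans. Amer.
Math. Soc. 271 (1982), 423--435.
\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property
(T)}, Cambridge University Press, 2008.
\bibitem{BK} B. Blackadar and E. Kirchberg, \emph{Generalized inductive limits
of finite-dimensional C*-algebras}, Math. Ann. 307 (1997), 343--380.
\bibitem{CM} B. Collins and C. Male, \emph{The strong asymptotic freeness of
Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014),
147--163.
\bibitem{Eck} C. Eckhardt, \emph{Non-MF groups and non-finite full group
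C*-algebras}, preprint, 2026 (cited from memory, for attribution only).
\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of
random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann. of
Math. 162 (2005), 711--775.
\bibitem{HS} D. Hadwin and J. Shen, \emph{Some examples of Blackadar and
Kirchberg's MF algebras}, Internat. J. Math. 21 (2010), 1239--1266.
\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples
to the Baum--Connes conjecture}, Geom. Funct. Anal. 12 (2002), 330--354.
\bibitem{JP} M. Junge and G. Pisier, \emph{Bilinear forms on exact operator
spaces and $B(H)\otimes B(H)$}, Geom. Funct. Anal. 5 (1995), 329--363.
\bibitem{OAI} OpenAI, \emph{A counterexample to Kaplansky's quasitrace
conjecture and failure of tensor-product stable finiteness}, preprint, 2026,
github.com/openai/math.
\bibitem{Oz} N. Ozawa, \emph{An application of expanders to
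$\mathbb B(\ell_2)\otimes\mathbb B(\ell_2)$}, J. Funct. Anal. 198 (2003),
499--510.
\bibitem{Pi} G. Pisier, \emph{Introduction to operator space theory}, Cambridge
University Press, 2003.
\bibitem{Sp} J. \v Spakula, \emph{Non-$K$-exact uniform Roe C*-algebras}, arXiv
preprint, July 2009.
\bibitem{Wa} S. Wassermann, \emph{C*-algebras associated with groups with
Kazhdan's property T}, Ann. of Math. 134 (1991), 423--431.
\end{thebibliography}

\end{document}
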